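\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\level}{\mathrm{level}}
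\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp Local $L^2$-Bounds for the Eisenstein Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jana and Kamber conjectured that the squared local $L^2$-norm of a unitary Eisenstein series, induced from a parabolic subgroup of corank $r$, is at most of the order of the $r$-th power of the logarithm of its parameters. We prove the averaged form of this conjecture for the inner forms of $\GL_n$, the quasi-split classical groups and $G_2$. The inducing form may be cuspidal or residual, and the bound is uniform in the spectral parameter, the level and the weight.

For $\GL_n$ an average over a ball of inverse logarithmic radius suffices. For truncated Eisenstein series, an average over substantially smaller balls would imply standard zero-free regions for Rankin--Selberg $L$-functions, and such regions in turn imply the pointwise conjecture. All of this follows from one pointwise inequality, valid for every reductive group.
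\end{abstract}

\maketitle

\section{Introduction}

Whenever the continuous spectrum appears in a spectral expansion on an arithmetic quotient, one has to know how much mass a unitary Eisenstein series can put on a compact set. Jana and Kamber \cite{JK} formulated a precise conjecture on this mass, and used the trace formula to obtain the first general results towards it. The trace formula sees a given Eisenstein series only together with all the others of the same cuspidal datum, and this is costly when the level is large or the inducing form is residual. In this paper we estimate each Eisenstein series by itself.

\subsection{Local \texorpdfstring{$L^2$}{L2}-bound}

We use the notation of \cite{JK}. Let $G$ be a connected reductive group over a number field $F$, let $P$ be a standard parabolic subgroup with Levi subgroup $M$, and put
\[ r:=\dim\fa_M^G. \]
Let $\pi\in\Pi_2(M)$ be a discrete automorphic representation, let $\tau\in\widehat{K_\infty}$, and let $K\subset K_f$ be an open subgroup. We consider the Eisenstein series $\Eis(\varphi,\lambda)$, where $\lambda\in i(\fa_M^G)^*$ and $\varphi$ is a unit vector in the space $\calA^2_\pi(P)^{\tau,K}$ of $K$-invariant forms of type $\tau$ induced from $\pi$. Let $\Lambda^T$ be Arthur's truncation operator, with $T$ sufficiently dominant in terms of $G$. Writing $\nu$ for Casimir eigenvalues, we set
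\[ \sfC:=3+|\nu(\pi_\infty)|+|\nu(\tau)|+\level(K),\qquad \ell(\lambda):=\|T\|+\log(\sfC+\|\lambda\|). \]
The conjecture \cite[(1.3)]{JK} is that for a compact set $\Omega\subset G(F)\backslash G(\bbA)^1$
\begin{equation}\label{eq:pointwise}
\int_\Omega|\Eis(\varphi,\lambda)(g)|^2\dd g\ll_\Omega\big(\log(\sfC+\|\lambda\|)\big)^r,
\end{equation}
and in particular that
\begin{equation}\label{eq:average}
\int_{\|\lambda-\lambda_0\|\le1}\int_\Omega|\Eis(\varphi,\lambda)(g)|^2\dd g\dd\lambda\ll_\Omega\big(\log(\sfC+\|\lambda_0\|)\big)^r.
\end{equation}
For a suitable $T=T(\Omega)$ the integral over $\Omega$ is at most $\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2$, and we always estimate this larger quantity.

In the spherical case, \eqref{eq:pointwise} is classical for $\GL_2$ and is due to Zhang \cite{Zha} for the most degenerate series on $\GL_n$, while Miller \cite{Mil} treated \eqref{eq:average} for $\GL_3$. For general Eisenstein series on $\GL_n$, pointwise bounds of polynomial strength were given by Lapid \cite{Lap06} for cuspidal $\pi$ and by Chaudouard \cite{Cha} for discrete $\pi$; see also \cite{Boi}.

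The strongest general results that we know of are those of \cite{JK}. They assume the properties (TWN+) and (BD) of Finis, Lapid and M\"uller. Theorem 2 of \cite{JK} proves \eqref{eq:average} when $\pi$ is cuspidal and is fixed by no non-trivial Weyl element. For an arbitrary cuspidal datum $\chi=(M_1,\sigma)$, and for trivial $\tau$, Theorem 3 of \cite{JK} gives
\begin{equation}\label{eq:JK}
\int_{\|\lambda-\lambda_0\|\le1}\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\dd\lambda\ll\big(\|T\|\log(\sfC+\|\lambda_0\|)\big)^{\dim\fa_{M_1}^G}F(\chi;\mathrm{triv},K),
\end{equation}
where $F(\chi;\tau,K):=\sum_Q\dim\calA^2_\chi(Q)^{\tau,K}$. This factor is typically a positive power of the level. Moreover, the exponent exceeds $r$ when $\varphi$ is residual. On $\GL_n$ it can be $n-1$ while $r=1$.

\subsection{Main results}

We begin with $\GL_n$, where the result is strongest and needs no further notation.

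\begin{theorem}\label{thm:gln}
Let $G=\GL_n$. Let $P,\pi,\tau,K$ be arbitrary and let $\varphi\in\calA^2_\pi(P)^{\tau,K}$ be a unit vector. For every $\lambda_0\in i(\fa_M^G)^*$ and every $h$ with $\ell(\lambda_0)^{-1}\le h\le1$ we have
\[ \frac1{h^r}\int_{\|\lambda-\lambda_0\|\le h}\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\dd\lambda\ll\ell(\lambda_0)^r. \]
The implied constant depends only on $n$ and $F$.
\end{theorem}

The case $h=1$ is the full conjecture \eqref{eq:average} for $\GL_n$. The exponent $r$ cannot be lowered (Remark \ref{rem:sharp}). The range of $h$ cannot be substantially enlarged without proving new zero-free regions (Remark \ref{rem:window}).

For other groups we need a quantity that describes the residual spectrum attached to a cuspidal datum $\chi$.

\begin{defn}\label{def:kappa}
Let $\calE=\calE(\chi;\tau,K)$ be the finite set of triples $(Q,Q_1,\xi)$, where $Q_1\subsetneq Q$ are semi-standard parabolic subgroups and $\xi\in(\fa_{Q_1}^Q)^*$ is a cuspidal exponent along $Q_1$ of a form in $\calA^2_\chi(Q)^{\tau,K}$. Each such exponent can be written as
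\begin{equation}\label{eq:exponent}
\xi=-\sum_{\gamma\in\Delta_{Q_1}^Q}c_\gamma\gamma,\qquad 0<c_\gamma\ll1.
\end{equation}
Let $\delta$ be the minimum of $1$ and all the $c_\gamma$, and put $\kappa:=\#\calE+\delta^{-2}$.
\end{defn}

Unlike $F(\chi;\tau,K)$, the number $\kappa$ involves no multiplicities or dimensions.

\begin{theorem}\label{thm:general}
Assume that $G$ satisfies (TWN+) and (BD). For every cuspidal datum $\chi$, every unit vector $\varphi\in\calA^2_{\chi,\pi}(P)^{\tau,K}$ and every $\lambda_0\in i(\fa_M^G)^*$ we have
\[ \int_{\|\lambda-\lambda_0\|\le1}\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\dd\lambda\ll\big(\ell(\lambda_0)+\kappa\big)^r. \]
If $G$ has the same derived group as an inner form of $\GL_n$, a quasi-split classical group or $G_2$, then both assumptions hold and $\kappa\ll1$. Hence \eqref{eq:average} holds for these groups.
\end{theorem}

\begin{remark}\label{rem:hyp}
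These are all the groups for which Finis and Lapid prove (TWN+) in \cite[Theorem 3.11]{FL17}. As there and in \cite{JK}, the case of classical groups relies on the classification of Arthur and Mok \cite{Art13,Mok}. Property (BD) is proved for these groups in \cite{FL19}, except for classical groups at dyadic places. It follows for every $G$ on combining \cite[Theorems 1 and 4]{FL19} with the support bound for supercuspidal matrix coefficients in the recent preprint of Glazer, Lapid, Mao and Shusterman \cite{GLMS}.
\end{remark}

Both theorems come from a pointwise inequality that needs no hypothesis. We use the following notation.
\begin{itemize}
\item For $Q\in\calP(M)$ put $V_Q:=\calA^2_{\chi,\pi}(Q)^{\tau,K}$.
\item Let $\alpha$ be a reduced root of $P$. If $Q,Q'\in\calP(M)$ are adjacent along $\alpha\in\Delta_Q$, the intertwining operator $M_{Q'|Q}(\lambda)\colon V_Q\to V_{Q'}$ is a function $m_{Q'|Q}(s)$ of $s=\la\lambda,\alpha^\vee\ra$.
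\item Let $Z_\alpha$ be the multiset of poles of these functions in $\Re s>0$, each counted with the largest order that occurs. For $s\in i\R$ put
\[ \fd_\alpha(s):=\max_{Q,Q'}\|m'_{Q'|Q}(s)\|+\sum_{\rho\in Z_\alpha}\frac{\Re\rho}{|s-\rho|^2}. \]
\end{itemize}

\begin{theorem}\label{thm:pointwise}
Let $G$ be arbitrary. For every unit vector $\varphi\in V_P$ and every $\lambda\in i(\fa_M^G)^*$ we have
\[ \|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll\sum_{\substack{w\in W(M)\\ w\pi\cong\pi}}\ \sum_B\ \prod_{\alpha\in B}\Big(\|T\|+\delta^{-2}+\fd_\alpha(\la w\lambda,\alpha^\vee\ra)\Big), \]
where $B$ runs over the sets of reduced roots of $P$ that are bases of $(\fa_M^G)^*$.
\end{theorem}

Only first derivatives occur, and they are taken in linearly independent directions, even when $\lambda$ is singular.

\subsection{Applications to the pointwise bound}

Let $G=\GL_n$. By M{\oe}glin and Waldspurger \cite{MW89} we have $\pi=\bigotimes_{i=1}^{r+1}\operatorname{Speh}(\sigma_i,k_i)$, with $\sigma_i$ cuspidal on some $\GL_{n_i}$. Let $\lambda$ act on the $i$-th factor by $|\det|^{\lambda_i}$. Let $z(\lambda)$ be the minimum of $1$ and of the distances $|1+\lambda_i-\lambda_j-\rho|$, where $i\ne j$, $k_i=k_j$, and $\rho$ is a non-trivial zero of $L(s,\sigma_i\times\tilde\sigma_j)$.

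\begin{theorem}\label{thm:zeros}
Let $G=\GL_n$ and let $\varphi\in\calA^2_\pi(P)^{\tau,K}$ be a unit vector.
\begin{enumerate}
\item For all $\lambda\in i(\fa_M^G)^*$ we have $\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll(\ell(\lambda)+z(\lambda)^{-1})^r$.
\item Let $\pi=\sigma_1\otimes\sigma_2$ be cuspidal with $\sigma_1\not\cong\sigma_2$. If $\rho$ is a non-trivial zero of $L(s,\sigma_1\times\tilde\sigma_2)$ and $\lambda_1-\lambda_2=i\Im\rho$, then
$(1-\Re\rho)^{-1}\ll\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2+\ell(\lambda)$.
\end{enumerate}
\end{theorem}

By a \emph{standard zero-free region} for $L(s,\sigma\times\tilde\sigma')$ we mean that there is no zero at all in
\[ \Re s\ge1-c/\log\big(\mathfrak{c}(\sigma)\mathfrak{c}(\sigma')(3+|\Im s|)\big), \]
where $\mathfrak c$ is the analytic conductor. By (1), such regions imply
\begin{equation}\label{eq:pointwise-trunc}
\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll\ell(\lambda)^r,
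\end{equation}
and hence \eqref{eq:pointwise}. Conversely, apply (2) with a lowest $K_\infty$-type and the smallest possible level. This shows that \eqref{eq:pointwise-trunc} for all $n$ implies a standard zero-free region for every pair $\sigma\not\cong\sigma'$. The known zero-free regions give the following.

\begin{cor}\label{cor:pointwise}
Let $G=\GL_n$.
\begin{enumerate}
\item The bound \eqref{eq:pointwise-trunc} holds if the $k_i$ are pairwise distinct.
\item If $n\le4$, or if all $n_i\le2$, then \eqref{eq:pointwise-trunc} holds with a constant that depends also on $\level(K)$. This dependence disappears if the quadratic Hecke $L$-functions of $F$ have no Landau--Siegel zeros.
\item For any fixed $\varphi$ and $T$ we have $\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\ll_{\varphi,T,\epsilon}(1+\|\lambda\|)^\epsilon$.
\end{enumerate}
\end{cor}

For $F=\Q$, the absence of Landau--Siegel zeros is the main result of the preprint \cite{OAI}.

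\begin{remark}
Two parts of the conjecture remain open. We do not prove \eqref{eq:pointwise} for all $n$, and Theorem \ref{thm:zeros} shows what a proof through truncated norms would entail. We also do not prove (TWN+) for any new group. When $r=1$ and $\pi$ is cuspidal with trivial stabilizer, the integral in Theorem \ref{thm:general} is essentially the winding number that this property bounds.
\end{remark}

\subsection{High level sketch for the proof of Theorem \ref{thm:pointwise}}

Two obstacles to using the Maass--Selberg relations in higher rank are described in \cite[\S1.4]{JK}. For residual $\varphi$ the relations hold only as $T\to\infty$, with an error that is not uniform. For singular $\lambda$ they involve high derivatives of intertwining operators.

We deal with the first in Section \ref{sec:error}. Along a ray in $T$ the squared norm is an exponential polynomial, and the Maass--Selberg expression is its unitary part, as in \cite{Art82a,Lap22}. This function has boundedly many terms and is increasing. These two facts force the unitary part to control the whole function.

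For the second, we write the Maass--Selberg expression as a sum of values $\calM^T(w\lambda,\lambda)$ of a kernel in two variables. Its diagonal values are controlled by the formula of Finis, Lapid and M\"uller \cite{FL11,FLM11}. In Section \ref{sec:kernel} we prove that the kernel is positive semi-definite once the poles of the intertwining operators have been removed. The Cauchy--Schwarz inequality then reduces everything to the diagonal. In rank one this is the classical positivity of the de Branges--Rovnyak kernel of an inner function, familiar from Lax--Phillips scattering. In higher rank we adapt the decomposition of a polytope into signed cones, due to Lawrence and Varchenko and, for root systems, to Arthur.

\subsection{Conventions}

Implied constants depend only on $G$, $F$ and the usual fixed choices, unless indicated otherwise. Norms of operators are operator norms. Zeros and poles are counted with their orders, and the order of a pole of an operator-valued function is the largest order among its matrix coefficients. We assume that $\|T\|\ge1$.

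\section{Preliminaries}

We collect the known results that we use.

\subsection{Exponents}\label{sec:exponents}

Let $f$ be an automorphic form and $Q$ a parabolic subgroup. Let $f_Q$ be the constant term along $Q$, divided by the square root of the modular character. Then $H\mapsto f_Q(e^Hx)$, $H\in\fa_Q$, is a sum of terms $p(H)e^{\la\xi,H\ra}$ with $p$ a polynomial, and the $\xi$ that occur are the \emph{exponents} along $Q$. The \emph{cuspidal exponents} are those of the cuspidal component of $f_Q$. A form is determined by its cuspidal components \cite[I.3]{MW95}. So every exponent along $Q$ is the restriction of a cuspidal exponent along some $Q_1\subset Q$.

\begin{enumerate}
\item[(E1)] For all $f$ with a given infinitesimal character, the exponents lie in one set of size $O(1)$ and the polynomials have degree $O(1)$. Indeed, the centre of the enveloping algebra of $M_Q(F_\infty)$ is a module with $O(1)$ generators over that of $G(F_\infty)$.
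\item[(E2)] The cuspidal exponents of square-integrable forms are real, bounded and strictly negative, as in \eqref{eq:exponent}. The spaces $\calA^2_\chi(Q)^{\tau,K}$ are finite-dimensional. This is due to Langlands; see \cite[I.4.11, V.3]{MW95} and \cite[\S\S6, 7.2]{JK}.
\item[(E3)] For generic $\lambda$, every cuspidal exponent of $\Eis(\varphi,\lambda)$ along a standard parabolic subgroup has the form $w(\lambda+\xi)$. Here $\xi$ is a cuspidal exponent of $\varphi$ along a standard $P_1\subset P$, and $w$ is a Weyl element that keeps the roots in $\Delta_{P_1}^P$ positive. This follows from the constant term formula \cite[\S6]{BL}.
\end{enumerate}

\subsection{Truncation}

The operator $\Lambda^T$ is an orthogonal projection, and $\|\Lambda^{T+X}f\|_2\ge\|\Lambda^Tf\|_2$ for dominant $X$; see \cite[\S3.4]{JK}. Let $\Gamma_Q(\cdot,X)$ be the compactly supported functions on $\fa_Q^G$ of \cite[\S2]{Art81}, and let $\Lambda^{T,Q}$ be the partial truncation operators. The identity that defines $\Gamma_Q$ gives
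\begin{equation}\label{eq:variation}
\Lambda^{T+X}f(x)=\sum_{Q\supset P_0}\ \sum_{\gamma\in Q(F)\backslash G(F)}\Gamma_Q(H_Q(\gamma x)-T,X)\,\Lambda^{T,Q}f(\gamma x).
\end{equation}
By \cite[Lemma 2.2]{Art81},
\begin{equation}\label{eq:Gamma}
\int_{\fa_Q^G}\Gamma_Q(H,X)e^{\la\zeta,H\ra}\dd H=\sum_{Q'\supset Q}c_{Q,Q'}(\zeta)\,e^{\la\zeta,X_{Q'}\ra},
\end{equation}
where $X_{Q'}$ is the projection of $X$ to $\fa_{Q'}^G$ and the $c_{Q,Q'}$ are fixed rational functions.

\subsection{Intertwining operators}\label{sec:intertwining}

The operators $M_{Q'|Q}(\lambda)$ are holomorphic and unitary on $i(\fa_M^G)^*$, and $M_{Q''|Q}=M_{Q''|Q'}M_{Q'|Q}$. For adjacent $Q,Q'$ we write $m=m_{Q'|Q}$ as
\[ m(s)=n(s)R(s), \]
where $n$ is the scalar normalizing factor and $R$ is the normalized operator. Both are unitary on $i\R$, and $n$ is meromorphic of finite order \cite{Mul02}. Let $K(\mathfrak q)$ be the largest principal congruence subgroup in $K$. Then $R$ is a restriction of a multiple of $R_\infty\otimes\bigotimes_{v\in S}R_v$, where $S$ consists of the divisors of $\mathfrak q$ and a fixed finite set. We recall the following from \cite[\S5]{FLM15} and \cite[Appendix]{MS}; see also \cite[proof of Lemma 5.3]{JK}.
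\begin{enumerate}
\item[(R1)] $R_v$ is a rational function of $q_v^{-s}$ with $O(1)$ poles in $\C^\times$. Under (BD) its degree is $O(1+v(\mathfrak q))$.
\item[(R2)] $R_\infty$ is a rational function of $s$. Its poles are contained, as a multiset, in $O(1)$ progressions $\{\rho_j-ck:1\le k\le N\}$, where $c\asymp1$ and $\log N\ll\log\sfC$.
\end{enumerate}
Under (TWN+) and (BD) we have, by \cite[Lemma 5.6]{JK},
\begin{equation}\label{eq:winding}
\int_{t_0}^{t_0+1}\|m'(it)\|\dd t\ll\log(\sfC+|t_0|),\qquad t_0\in\R.
\end{equation}

\subsection{Arthur's inner product formula}

Let $\theta_Q$ and $Y_Q(T)$ be as in \cite[\S3.6]{JK}. If $Q,Q'$ are adjacent along $\alpha$, then $Y_Q(T)-Y_{Q'}(T)$ is a multiple of $\alpha^\vee$ of size $O(\|T\|)$. Define an operator on $V_P$ by
\begin{equation}\label{eq:kernel}
\calM^T(\lambda,\mu):=\sum_{Q\in\calP(M)}\frac{e^{\la\lambda-\mu,Y_Q(T)\ra}M_{Q|P}(\mu)^{-1}M_{Q|P}(\lambda)}{\theta_Q(\lambda-\mu)}.
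\end{equation}
It extends smoothly to all imaginary $\lambda,\mu$. If $w\in W(M)$ fixes $\pi$, then $M_{P|P}(w,\lambda)$ is a unitary operator on $V_P$. Put
\begin{equation}\label{eq:omega}
\omega^T(\varphi,\lambda):=\sum_{\substack{w\in W(M)\\ w\pi\cong\pi}}\big\la\calM^T(w\lambda,\lambda)M_{P|P}(w,\lambda)\varphi,\varphi\big\ra.
\end{equation}
Fix a regular dominant $X\in\fa_0^G$. For fixed $\varphi\in V_P$, $\lambda$ and $T$, Arthur's asymptotic formula \cite[\S9]{Art82a}, rewritten as in \cite[\S2]{Art82b}, gives
\begin{equation}\label{eq:arthur}
\|\Lambda^{T+tX}\Eis(\varphi,\lambda)\|_2^2-\omega^{T+tX}(\varphi,\lambda)\longrightarrow0\qquad(t\to\infty).
\end{equation}
If $\varphi$ is cuspidal, the difference vanishes identically by Langlands' formula.

\section{Removing the Error Term}\label{sec:error}

\begin{prop}\label{prop:error}
There is an integer $J\ll\delta^{-2}$ such that for all $\varphi\in V_P$ and $\lambda\in i(\fa_M^G)^*$
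\[ \|\Lambda^T\Eis(\varphi,\lambda)\|_2^2\le3\max_{j=0,\dots,J}|\omega^{T+jX}(\varphi,\lambda)|. \]
\end{prop}

The \emph{order} of an exponential polynomial $\sum_up_u(t)e^{ut}$ is $\sum_u(1+\deg p_u)$.

\begin{lemma}\label{lem:exp-poly}
Let $\lambda\in i(\fa_M^G)^*$ be generic and let $f=\Eis(\varphi,\lambda)$. For $t\ge0$ the function $I(t):=\|\Lambda^{T+tX}f\|_2^2$ is an exponential polynomial of order $O(1)$. Each of its exponents has real part either $0$ or at most $-c\delta$, where $c=c(G)>0$.
\end{lemma}

\begin{proof}
We write $I(t)=\la\Lambda^{T+tX}f,f\ra$, insert \eqref{eq:variation} and unfold. This gives
\[ I(t)=\sum_{Q\supset P_0}\int_{\fa_Q^G}\Gamma_Q(H,tX)\,g_Q(H+T_Q)\dd H, \]
where
\[ g_Q(H):=\int_{K_\infty K_f}\int_{M_Q(F)\backslash M_Q(\bbA)^1}(\Lambda^{T,Q}f_Q)(e^Hxk)\,\overline{f_Q(e^Hxk)}\dd x\dd k. \]
The integrals converge because $\Lambda^{T,Q}f_Q$ decays rapidly in $x$. The operator $\Lambda^{T,Q}$ commutes with translation by $e^H$. So, by (E1), $g_Q$ is a sum of $O(1)$ terms $p(H)e^{\la\xi_1+\bar\xi_2,H\ra}$, where $\deg p\ll1$ and $\xi_1,\xi_2$ are exponents of $f$ along $Q$. We apply $p(\partial_\zeta)$ to \eqref{eq:Gamma} and let $\zeta\to\xi_1+\bar\xi_2$ along a generic line. It follows that $I$ is an exponential polynomial of order $O(1)$, with exponents among the numbers $\la\xi_1+\bar\xi_2,X_{Q'}\ra$ for $Q'\supset Q$.

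By (E3) and \eqref{eq:exponent},
\[ \Re\la\xi_1,X_{Q'}\ra=-\sum_\gamma c_\gamma\la w\gamma,X_{Q'}\ra, \]
where each $w\gamma$ is a positive root and each $c_\gamma\ge\delta$. The same holds for $\xi_2$. Since $X_{Q'}$ is dominant, the numbers $\la w\gamma,X_{Q'}\ra$ are non-negative, and they lie in a fixed finite set. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:error}]
Both sides are continuous in $\lambda$, so we may take $\lambda$ generic. By \eqref{eq:kernel}, the function $\omega(t):=\omega^{T+tX}(\varphi,\lambda)$ is an exponential polynomial with imaginary exponents. The exponential polynomial $e:=I-\omega$ tends to zero by \eqref{eq:arthur}, so all its exponents have negative real part. Hence $e$ is the sum of the terms of $I$ with such exponents. By Lemma \ref{lem:exp-poly}, its order is at most some $N=N(G)$, and its exponents have real part at most $-\eta$, where $\eta:=\min(1,c\delta)$.

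For any such function and any integer $k\ge0$ we have
\begin{equation}\label{eq:recurrence}
|e(k)|\ll_N(1+k)^Ne^{-\eta k}\max_{j=0,\dots,N-1}|e(j)|.
\end{equation}
Indeed, if $u$ is one of the exponents, then $e_1(t):=e(t+1)-\exp(u)e(t)$ has smaller order, and
\[ e(k)=\exp(uk)e(0)+\sum_{j<k}\exp\big(u(k-1-j)\big)e_1(j). \]
So \eqref{eq:recurrence} follows by induction on $N$.

By \eqref{eq:recurrence} there is $J$ with $N\le J\ll\delta^{-2}$, depending only on $G$ and $\delta$, such that $|e(J)|\le\frac12\max_{j<N}|e(j)|$. Put $A:=\max_{j\le J}|\omega(j)|$. Since $I$ is non-negative and increasing, we have $|e(j)|\le I(J)+A$ for $j<N$. Therefore
\[ I(J)\le A+|e(J)|\le A+\tfrac12\big(I(J)+A\big), \]
and so $I(0)\le I(J)\le3A$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\varphi$ be a unit vector and let $\lambda$ be fixed by no $w\ne1$. The term $w=1$ of $\omega(t)$ is a polynomial of degree $r$, whose leading coefficient is the volume of a fixed polytope. The other terms are $O_{\varphi,\lambda,T}(t^{r-1})$. Thus $I(t)\sim ct^r$ with $c>0$. By Fatou's lemma, the exponent $r$ in Theorems \ref{thm:gln} and \ref{thm:general} is optimal.
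\end{remark}

\section{A Bound on a Two-Variable Kernel}\label{sec:kernel}

This section involves no automorphic forms. We call an operator-valued function \emph{inner} if it is holomorphic near $\Re s\ge0$, has norm at most $1$ on this half-plane, and is unitary on $i\R$.

Let $\fa$ be a Euclidean space of dimension $r$. Let $\Phi\subset\fa$ be a finite spanning set of non-zero, pairwise non-proportional vectors. We assume that the chambers cut out in $\fa^*$ by the hyperplanes $\la\cdot,\alpha\ra=0$, $\alpha\in\Phi$, are simplicial. For a chamber $Q$, let $\Delta_Q\subset\pm\Phi$ be the basis of $\fa$ that defines the walls of $Q$ and is positive on $Q$. Put
\[ \theta_Q(\zeta):=\vol(\fa/\Z\Delta_Q)^{-1}\prod_{\alpha\in\Delta_Q}\la\zeta,\alpha\ra. \]

\begin{defn}\label{def:family}
A \emph{family} consists of scalar inner functions $b_\alpha$, $\alpha\in\Phi$, and of maps $U_Q(\lambda)\colon V\to V_Q$ between finite-dimensional Hilbert spaces, holomorphic near $i\fa^*$ and unitary on $i\fa^*$. We require that, whenever $Q$ and $Q'$ are adjacent along $\alpha\in\Phi\cap\Delta_Q$,
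\[ U_{Q'}(\lambda)U_Q(\lambda)^{-1}=\Theta_{Q'|Q}(\la\lambda,\alpha\ra),\qquad\text{with }b_\alpha\Theta_{Q'|Q}\text{ inner}. \]
The family is \emph{inner} if all $b_\alpha=1$.
\end{defn}

To a family we attach the kernel
\[ \calM(\lambda,\mu):=\sum_Q\frac{U_Q(\mu)^{-1}U_Q(\lambda)}{\theta_Q(\lambda-\mu)}. \]
The numerators for two adjacent chambers agree on the hyperplane $\la\lambda-\mu,\alpha\ra=0$. So the poles cancel in pairs, as in \cite[Lemma 6.2]{Art81}, and $\calM$ is holomorphic near $i\fa^*\times i\fa^*$. For $s\in i\R$ and $\lambda\in i\fa^*$ we put
\[ d_\alpha(s):=|b_\alpha'(s)|+\max_{Q,Q'}\|\Theta_{Q'|Q}'(s)\|,\qquad D(\lambda):=\sum_B\prod_{\alpha\in B}d_\alpha(\la\lambda,\alpha\ra). \]
The maximum is over pairs adjacent along $\alpha$, and $B\subset\Phi$ runs over the bases of $\fa$.

\begin{prop}\label{prop:kernel}
For every family and all $\lambda,\mu\in i\fa^*$ we have
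\[ \|\calM(\lambda,\mu)\|\ll\sqrt{D(\lambda)D(\mu)}. \]
The implied constant depends only on $\Phi$.
\end{prop}

We prove this for inner families in the next two subsections, and then remove the restriction.

\subsection{Positivity}

\begin{lemma}\label{lem:positive}
The kernel of an inner family is positive semi-definite on $i\fa^*$. In particular,
\[ \|\calM(\lambda,\mu)\|^2\le\|\calM(\lambda,\lambda)\|\,\|\calM(\mu,\mu)\|. \]
\end{lemma}

\begin{proof}
If $\Theta$ is inner, then so is $\Theta(-s)^{-1}=\Theta(\bar s)^*$. Hence $U_{Q'}U_Q^{-1}$ is an inner function of $\la\lambda,\alpha\ra$ whenever $Q,Q'$ are adjacent along $\alpha\in\Delta_Q$, whether $\alpha$ lies in $\Phi$ or in $-\Phi$.

Let $\calH:=L^2(i\fa^*,V)$. With dual measures, for each chamber $Q$ the formula
\[ f_Q(H):=\int_{i\fa^*}U_Q(\lambda)f(\lambda)e^{\la\lambda,H\ra}\dd\lambda \]
defines a unitary map $f\mapsto f_Q$ from $\calH$ onto $L^2(\fa,V_Q)$. For two chambers $Q,Q_0$ consider the cone
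\[ C(Q,Q_0):=\Big\{\sum_{\alpha\in\Delta_Q}x_\alpha\alpha:\ x_\alpha\le0\text{ if }\alpha>0\text{ on }Q_0,\quad x_\alpha\ge0\text{ if }\alpha<0\text{ on }Q_0\Big\}. \]
Let $k(Q,Q_0)$ be the number of $\alpha\in\Delta_Q$ that are negative on $Q_0$. The cone $C(Q_0,Q_0)$ is the set of all vectors that are non-positive on $Q_0$, so it contains $C(Q,Q_0)$. For $\Re\zeta\in Q_0$ we have
\begin{equation}\label{eq:cone}
(-1)^{k(Q,Q_0)}\int_{C(Q,Q_0)}e^{\la\zeta,H\ra}\dd H=\theta_Q(\zeta)^{-1}.
\end{equation}
Let $p_{Q,Q_0}$ be the orthogonal projection of $\calH$ that multiplies $f_Q$ by the indicator function of $C(Q,Q_0)$, and put
\[ \Pi:=\sum_Q(-1)^{k(Q,Q_0)}p_{Q,Q_0}. \]

\emph{The operator $\Pi$ has kernel $\calM$.} Let $f,g\in\calH$ be smooth and compactly supported, and fix $\zeta\in Q_0$. For small $\epsilon>0$ define $f_Q^\epsilon$ like $f_Q$, with $U_Q(\lambda+\epsilon\zeta)$ in place of $U_Q(\lambda)$. Then $f_Q^\epsilon\to f_Q$ in $L^2$ as $\epsilon\to0$, and $e^{\epsilon\la\zeta,H\ra}\le1$ on $C(Q,Q_0)$. Using \eqref{eq:cone} we get
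\begin{align*}
\la\Pi f,g\ra&=\lim_{\epsilon\to0}\sum_Q(-1)^{k(Q,Q_0)}\int_{C(Q,Q_0)}e^{\epsilon\la\zeta,H\ra}\la f_Q^\epsilon(H),g_Q(H)\ra\dd H\\
&=\lim_{\epsilon\to0}\iint\la\calM(\lambda+\epsilon\zeta,\mu)f(\lambda),g(\mu)\ra\dd\lambda\dd\mu\\
&=\iint\la\calM(\lambda,\mu)f(\lambda),g(\mu)\ra\dd\lambda\dd\mu.
\end{align*}
In particular $\Pi$ does not depend on $Q_0$. It is self-adjoint, because $\calM(\lambda,\mu)^*=\calM(\mu,\lambda)$.

\emph{The operator $\Pi$ is idempotent.} Let $\calH_0$ be the space of $f$ such that $f_Q$ is supported in $C(Q,Q)$ for every $Q$. For $Q\ne Q_0$ the cones $C(Q,Q)$ and $C(Q,Q_0)$ meet in a null set. Hence $\Pi f=f$ for $f\in\calH_0$.

Now let $f\in\calH$ and put $g:=p_{Q,Q_0}f$, so that $g_Q$ is supported in $C(Q_0,Q_0)$. Follow a minimal gallery from $Q$ to $Q_0$. Each step, from a chamber $Q_1$ to the next chamber $Q_2$, crosses a wall $\alpha\in\Delta_{Q_1}$ that is negative on $Q_0$. Thus $\alpha\in C(Q_0,Q_0)$. The function $g_{Q_2}$ is obtained from $g_{Q_1}$ by a Fourier multiplier $\Theta(\la\lambda,\alpha\ra)$ with $\Theta$ inner. We apply the Paley--Wiener theorem on the lines parallel to $\alpha$. It shows that this multiplier preserves the property of being supported in a closed set stable under adding $\R_{\ge0}\alpha$. Hence $g_{Q_0}$ is supported in $C(Q_0,Q_0)$, and therefore so is $(\Pi f)_{Q_0}$. As $Q_0$ is arbitrary, $\Pi f\in\calH_0$.

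Thus $\Pi$ is an orthogonal projection, and $\la\Pi f,f\ra\ge0$. Letting $f$ approximate a finite sum of point masses, we obtain $\sum_{j,k}\la\calM(\lambda_j,\lambda_k)v_j,v_k\ra\ge0$. The last assertion is the Cauchy--Schwarz inequality.
\end{proof}

For $r=1$ the lemma gives two classical facts. If $\Theta$ is inner, $b$ is a scalar inner function and $s,s'\in i\R$, then
\begin{equation}\label{eq:rank-one}
-\Theta(s)^{-1}\Theta'(s)\ge0,\qquad\Big|\frac{b(s)-b(s')}{s-s'}\Big|^2\le|b'(s)|\,|b'(s')|.
\end{equation}

\subsection{The diagonal}

We first set up an induction on $r$. Multiplying all $U_Q$ on the right by one unitary-valued function does not change $\|\calM\|$ or $D$. So we may assume that $U_{Q_0}=1$ for any one chamber $Q_0$. For $r=0$ we have $\|\calM\|=D=1$.

Let $\varpi$ run over the unit vectors on the extreme rays of the chambers. The chambers $Q$ with $\varpi\in\bar Q$ correspond to the chambers of $\Phi\cap\varpi^\perp$, where $\varpi^\perp\subset\fa$. Any two of them are joined by a gallery whose walls contain $\varpi$. After the normalization above, the corresponding $U_Q$ therefore form a family of rank $r-1$. We denote its data by $\theta_Q^\varpi$ and $D^\varpi$. Its kernel is, up to unitary factors,
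\[ \calM^\varpi(\lambda,\mu):=\sum_{Q:\,\varpi\in\bar Q}\frac{U_Q(\mu)^{-1}U_Q(\lambda)}{\theta_Q^\varpi(\lambda-\mu)}. \]
A basis of $\varpi^\perp$ together with a vector outside it is a basis of $\fa$. Hence
\begin{equation}\label{eq:bases}
d_\alpha(\la\lambda,\alpha\ra)D^\varpi(\lambda)\le D(\lambda)\qquad\text{if }\la\varpi,\alpha\ra\ne0.
\end{equation}
Expanding $\zeta$ in the basis formed by the $\varpi\in\bar Q$, we find
\begin{equation}\label{eq:euler}
\frac{\zeta}{\theta_Q(\zeta)}=\sum_{\varpi\in\bar Q}\frac{\varpi}{\theta_Q^\varpi(\zeta)}.
\end{equation}
Indeed, if $\alpha\in\Delta_Q$ is the element outside $\varpi^\perp$, then the coefficient of $\varpi$ in $\zeta$ is $\la\zeta,\alpha\ra/\la\varpi,\alpha\ra$, and $\la\varpi,\alpha\ra$ is the ratio of the two covolumes.

The next lemma also follows from the combinatorial formula of \cite{FL11}. We give a direct proof.

\begin{lemma}\label{lem:diagonal}
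For an inner family we have $\|\calM(\lambda,\lambda)\|\ll D(\lambda)$.
\end{lemma}

\begin{proof}
Assume that $U_{Q_0}=1$. The function $h_\varpi:=U_Q^{-1}\partial_\varpi U_Q$ is the same for all $Q$ with $\varpi\in\bar Q$, because the transition functions between these chambers are constant in the direction $\varpi$. Writing $U_Q$ as a product along a gallery from $Q_0$, we see that
\begin{equation}\label{eq:h}
\|h_\varpi(\lambda)\|\ll\sum_{\alpha\in\Phi:\ \la\varpi,\alpha\ra\ne0}d_\alpha(\la\lambda,\alpha\ra).
\end{equation}
For generic $\zeta$ and small $x\in\C$ we have
\[ x^r\calM(\lambda+x\zeta,\lambda)=\sum_Q\frac{U_Q(\lambda)^{-1}U_Q(\lambda+x\zeta)}{\theta_Q(\zeta)}. \]
By \eqref{eq:euler}, the derivative of the right-hand side in $x$ is
\[ x^{r-1}\sum_\varpi\calM^\varpi(\lambda+x\zeta,\lambda)\,h_\varpi(\lambda+x\zeta). \]
Comparing the coefficients of $x^{r-1}$ gives
\[ r\,\calM(\lambda,\lambda)=\sum_\varpi\calM^\varpi(\lambda,\lambda)\,h_\varpi(\lambda). \]
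We conclude by induction, using \eqref{eq:h} and \eqref{eq:bases}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kernel}}

The two lemmata settle the case of inner families. In general we use induction on $r$.

Fix $\alpha\in\Phi$. We multiply $U_Q$ by $b_\alpha(\la\lambda,\alpha\ra)$ for every $Q$ on which $\alpha<0$, and then replace $b_\alpha$ by $1$. The transition functions along $\alpha$ get multiplied by $b_\alpha$, and the others do not change. So we obtain a new family, in which no $d_\beta$ has increased. Put $\zeta:=\lambda-\mu$, $s:=\la\lambda,\alpha\ra$ and $s':=\la\mu,\alpha\ra$. For generic $\zeta$, the new kernel $\tilde\calM$ satisfies
\begin{align*}
\tilde\calM(\lambda,\mu)-\calM(\lambda,\mu)&=\Big(\frac{b_\alpha(s)}{b_\alpha(s')}-1\Big)\sum_{Q:\ \alpha<0\text{ on }Q}\frac{U_Q(\mu)^{-1}U_Q(\lambda)}{\theta_Q(\zeta)}\\
&=\frac{b_\alpha(s)-b_\alpha(s')}{b_\alpha(s')(s-s')}\sum_{\varpi:\ \la\varpi,\alpha\ra<0}\la\varpi,\alpha\ra\,\calM^\varpi(\lambda,\mu).
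\end{align*}
For the second equality we pair \eqref{eq:euler} with $\alpha$. We also use that if $\alpha<0$ on $Q$ then $\la\varpi,\alpha\ra\le0$ for all $\varpi\in\bar Q$, and that if $\la\varpi,\alpha\ra<0$ then $\alpha<0$ on every $Q$ with $\varpi\in\bar Q$.

By \eqref{eq:rank-one}, the induction hypothesis and \eqref{eq:bases}, the last expression is $O(\sqrt{D(\lambda)D(\mu)})$. By continuity this bound holds for all $\zeta$. After treating each $\alpha\in\Phi$ in turn we reach an inner family, and the proposition follows. \qed

\section{Bounds for a General Reductive Group}

In this section we prove Theorems \ref{thm:pointwise} and \ref{thm:general}.

\subsection{Proof of Theorem \ref{thm:pointwise}}

We may assume that the series in the definition of each $\fd_\alpha$ converges, as otherwise there is nothing to prove. Then the Blaschke product $B_\alpha$ of the right half-plane with zeros $Z_\alpha$ is inner, and
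\begin{equation}\label{eq:blaschke}
|B_\alpha'(s)|=2\sum_{\rho\in Z_\alpha}\frac{\Re\rho}{|s-\rho|^2},\qquad s\in i\R.
\end{equation}

\begin{lemma}\label{lem:inner}
The points of $Z_\alpha$ have real part $O(1)$. There is $c=c(G)\ge0$ such that $e^{-cs}B_\alpha(s)m_{Q'|Q}(s)$ is inner whenever $Q,Q'$ are adjacent along $\alpha\in\Delta_Q$.
\end{lemma}

\begin{proof}
Write $m=m_{Q'|Q}$, and let $\varpi$ be the multiple of $\alpha$ with $\la\varpi,\alpha^\vee\ra=1$. There is $A=A(G)$ such that for $\Re s\ge A$, $x\in M(\bbA)^1$ and $k\in K_\infty K_f$ we have the absolutely convergent integral
\[ (m(s)\varphi)(xk)=\int_{(N_{Q'}\cap\bar N_Q)(\bbA)}\varphi(uxk)\,e^{s\la\varpi,H_Q(x^{-1}ux)\ra}\dd u; \]
see \cite[Lemma 7.1]{Art05}. This gives the first assertion. The function $\la\varpi,H_Q(\cdot)\ra$ is bounded above on $(N_{Q'}\cap\bar N_Q)(\bbA)$ by some $c=c(G)\ge0$. As $V_Q$ and $V_{Q'}$ are finite-dimensional, $e^{-cs}m(s)$ is bounded on $\Re s\ge A$. No uniformity is needed here.

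The function $\Theta:=e^{-cs}B_\alpha m$ is holomorphic on $\Re s\ge0$, unitary on $i\R$ and bounded on $\Re s\ge A$. By \S\ref{sec:intertwining}, $m$ is meromorphic of finite order. The minimum modulus theorem therefore gives $\|m(s)\|\le\exp(|s|^N)$, for some $N$, on a sequence of circles with radii tending to infinity. By the Phragm\'en--Lindel\"of principle, $\Theta$ is bounded on $0\le\Re s\le A$. So it is bounded on the whole half-plane, and its norm there is at most its norm on the boundary.
\end{proof}

We apply Section \ref{sec:kernel} with $\fa=\fa_M^G$, and with $\Phi$ the set of coroots of the reduced roots of $P$. The chambers correspond to the elements of $\calP(M)$. We take
\[ U_Q(\lambda):=e^{\la\lambda,Y_Q(T)\ra}M_{Q|P}(\lambda)|_{V_P},\qquad b_\alpha(s):=e^{-c'\|T\|s}B_\alpha(s). \]
The transition functions are $e^{-ys}m_{Q'|Q}(s)$, with $y$ real and $|y|\ll\|T\|$. By Lemma \ref{lem:inner} this is a family if $c'=c'(G)$ is large enough. Its kernel is $\calM^T$, and $d_\alpha\ll\|T\|+\fd_\alpha$ by \eqref{eq:blaschke}. Proposition \ref{prop:kernel} and \eqref{eq:omega} give
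\[ |\omega^T(\varphi,\lambda)|\ll\sum_{w\pi\cong\pi}\sqrt{D(w\lambda)D(\lambda)}\ll\sum_{w\pi\cong\pi}\sum_B\prod_{\alpha\in B}\big(\|T\|+\fd_\alpha(\la w\lambda,\alpha^\vee\ra)\big). \]
We use this with $T+jX$ in place of $T$ and apply Proposition \ref{prop:error}. \qed

\subsection{Counting poles}

We now assume (TWN+) and (BD). We call a multiset in $\C$ \emph{sparse} if, for all $A\ge1$ and $t\in\R$, it has $O_A(\kappa+\log(\sfC+|t|))$ points in the disc $|s-it|\le A$. We first treat cuspidal representations.

\begin{lemma}\label{lem:cuspidal}
Let $(M_1,\sigma)\in\chi$ with $|\nu(\sigma_\infty)|\ll\sfC$. Let $Q_1,Q_1'\in\calP(M_1)$ be adjacent, and let $m(s)$ be the corresponding operator on $\calA^2_{\chi,\sigma}(Q_1)^{\tau,K}\ne\{0\}$. Then the poles of $m$ in $\C$ are sparse.
\end{lemma}

\begin{proof}
By \cite[IV.3.11--12]{MW95}, the poles $s_0$ of $m$ in $\Re s>0$ are real and simple. At each of them the Eisenstein series of relative rank one has a non-zero square-integrable residue, whose cuspidal exponent is given by $-s_0$. This residue lies in $\calA^2_\chi(Q)^{\tau,K}$, where $Q$ is generated by $Q_1$ and $Q_1'$. So there are at most $\#\calE$ such poles.

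By the proof of Lemma \ref{lem:inner}, $\Theta:=e^{-cs}Bm$ is inner for a Blaschke product $B$ with at most $\#\calE$ factors. Each factor contributes at most $2\pi$ to $\int|B'(it)|\dd t$. So \eqref{eq:winding} gives
\begin{equation}\label{eq:Theta}
\int_{t_0-2A}^{t_0+2A}\|\Theta'(it)\|\dd t\ll_A\kappa+\log(\sfC+|t_0|).
\end{equation}

Consider the points of $\{\Re s>0,\ |s-it_0|\le A\}$ at which the whole operator $m$ vanishes, counted with the order of vanishing. Let $B_1$ be the finite Blaschke product with these zeros. Then $\Theta=B_1\Theta_1$ with $\Theta_1$ inner. By \eqref{eq:rank-one}, on $i\R$ we have
\[ -\Theta^{-1}\Theta'=|B_1'|-\Theta_1^{-1}\Theta_1'\ge|B_1'|. \]
Each zero of $B_1$ contributes at least $\pi$ to $\int_{t_0-2A}^{t_0+2A}|B_1'(it)|\dd t$. Hence, by \eqref{eq:Theta}, the zeros of $m$ in $\Re s>0$ are sparse.

Write $m=nR$. The poles of $R$ are sparse by (R1) and (R2), since $\sum_{v\in S}\log q_v\ll\log\sfC$. A zero of $n$ is either cancelled by a pole of $R$ or gives a zero of $m$. So the zeros of $n$ in $\Re s>0$ are sparse. Since $n(s)\overline{n(-\bar s)}=1$, the poles of $n$ in $\Re s<0$ are sparse, and hence so are the poles of $m$ there. There are no poles on $i\R$.
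\end{proof}

\begin{lemma}\label{lem:residual}
Each $Z_\alpha$ is sparse.
\end{lemma}

\begin{proof}
Let $Q,Q',m,\varpi$ be as in the proof of Lemma \ref{lem:inner}. Let $Q_1\subset Q$ be a semi-standard parabolic subgroup with Levi subgroup $M_1$, and define $Q_1'\subset Q'$ by $Q_1'\cap M=Q_1\cap M$. The cuspidal component of $\varphi\in V_Q$ along $Q_1$ has the form
\[ \sum_{\xi,\sigma,p}p(H_{Q_1}(x))\,e^{\la\xi,H_{Q_1}(x)\ra}\psi_{\xi,\sigma,p}(x),\qquad\psi_{\xi,\sigma,p}\in\calA^2_{\chi,\sigma}(Q_1)^{\tau,K}. \]
Here $\xi\in(\fa_{M_1}^M)^*$, $(M_1,\sigma)\in\chi$, and $p$ is a monomial on $\fa_{M_1}^M$. By (E1), applied to $M$, the triples $(\xi,\sigma,p)$ run over a set of size $O(1)$ that does not depend on $\varphi$, and $\deg p\ll1$. By (E2), $\xi$ is real and bounded. The representations $\pi_\infty$ and $\sigma_\infty\otimes e^\xi$ have the same infinitesimal character, so $|\nu(\sigma_\infty)|\ll\sfC$.

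The operators $M_{Q'|Q}$ and $M_{Q_1'|Q_1}$ are given by integration over the same group $N_{Q'}\cap\bar N_Q$, which is normalized by $M$. This integration commutes with taking cuspidal components along $Q_1\cap M$. Hence the cuspidal component of $m(s)\varphi$ along $Q_1'$ is
\begin{equation}\label{eq:component}
\sum_{\xi,\sigma,p}p(\partial_\zeta)\Big[e^{\la\xi+\zeta,H_{Q_1'}(x)\ra}\big(M_{Q_1'|Q_1}(s\varpi+\xi+\zeta)\psi_{\xi,\sigma,p}\big)(x)\Big]_{\zeta=0},
\end{equation}
where $\zeta\in(\fa_{M_1,\C}^M)^*$. This holds for large $\Re s$, and then for all $s$ by continuation.

The operator in \eqref{eq:component} is a product of $O(1)$ operators as in Lemma \ref{lem:cuspidal}. They are evaluated at the points $\la s\varpi+\xi+\zeta,\gamma^\vee\ra$, for certain roots $\gamma$ with $\la\varpi,\gamma^\vee\ra>0$. Taking $O(1)$ derivatives creates no new poles and multiplies the orders by $O(1)$. So the poles of \eqref{eq:component} lie in a sparse multiset that does not depend on $\varphi$ or $x$. The values of the cuspidal components span the dual space of $V_{Q'}$. Therefore the poles of $m$ are sparse.
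\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

Consider $\int_{t_0}^{t_0+1}\fd_\alpha(it)\dd t$. Since $\Re\rho\ll1$, a point $\rho\in Z_\alpha$ contributes $O((1+|\Im\rho-t_0|)^{-2})$ to it. Lemma \ref{lem:residual} and \eqref{eq:winding} thus give
\[ \int_{t_0}^{t_0+1}\fd_\alpha(it)\dd t\ll\kappa+\log(\sfC+|t_0|). \]
We integrate the inequality of Theorem \ref{thm:pointwise} over $\|\lambda-\lambda_0\|\le1$. For given $w$ and $B$ we use the coordinates $\la w\lambda,\alpha^\vee\ra$, $\alpha\in B$. The ball lies in a box with sides $O(1)$, and the integral over this box is a product of $r$ integrals, each of size $O(\ell(\lambda_0)+\kappa)$. This proves the first assertion.

In view of Remark \ref{rem:hyp}, it remains to show that $\kappa\ll1$ for the listed groups. It suffices that, for each Levi subgroup $L$ of $G$, the cuspidal exponents of all square-integrable automorphic forms on $L$ lie in one finite set. This property depends only on the derived group $L'$. Indeed, square-integrable automorphic forms on $L$ restrict to such forms on $L'$, and the restrictions span the discrete spectrum of $L'$; see \cite[Chapter 4]{HS}.

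For $G_2$ the property follows from the determination of the residual spectrum in \cite{Kim,KS,Zam}. In the other cases we may assume that $L$ is an inner form of a general linear group or a quasi-split classical group. By \cite{BR,Art13,Mok} and \cite{MW89}, every discrete automorphic representation of $L$ has a weak transfer to a general linear group which is an isobaric sum of unitary cuspidal representations twisted by half-integral powers of $|\det|$. A discrete representation with a cuspidal exponent $\xi$ is a subquotient of the representation induced from $\sigma\otimes e^\xi$, for some unitary cuspidal $\sigma$. We compare its transfer with those of the factors of $\sigma$, using the uniqueness of isobaric decompositions \cite{JS}. It follows that $\xi$ is a half-integral power of the absolute value of the reduced norm on each general linear factor. Since $\xi$ is bounded, it lies in a fixed finite set. \qed

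\section{Bounds for \texorpdfstring{$\GL_n$}{GL(n)}}

Let $G=\GL_n$. Here $\pi$ determines $\chi$, and $\delta\gg1$ by \cite{MW89}. Fix the root $\alpha$ with $\la\lambda,\alpha^\vee\ra=\lambda_i-\lambda_j$, and let $m=nR$ be one of the operators attached to it.

\subsection{Rankin--Selberg \texorpdfstring{$L$}{L}-functions}

Let $\fn$ be the conductor of $\sigma_i\times\tilde\sigma_j$, including the discriminant. Let $L^*(s)$ be $\fn^{s/2}$ times the product of the local $L$-factors of $\sigma_i\times\tilde\sigma_j$ over all places. This function has order one, has at most simple poles at $0$ and $1$ and no others, and is a unimodular multiple of $\overline{L^*(1-\bar s)}$. Its zeros $\rho$ lie in $0<\Re\rho<1$. The analytic conductors of the $\sigma_i$ and of their convolutions are $\sfC^{O(1)}$; see \cite[\S5.2]{FLM15}. For $\eta\ge0$ put
\[ S(\eta,t):=\sum_\rho\Re\frac1{1+\eta+it-\rho}. \]
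The next lemma is a standard tool in log-free zero density estimates; compare \cite{ST}.

\begin{lemma}\label{lem:zeros}
For $0<\eta\ll1$ we have $S(\eta,t)\ll\eta^{-1}+\log(\sfC+|t|)$.
\end{lemma}

\begin{proof}
Let $\Sigma:=\sigma_i|\det|^{it}\boxplus\sigma_j$. The completed $L$-function of $\Sigma\times\tilde\Sigma$ is a product of four functions as above, one of which is $L^*(s+it)$. By Hadamard factorization, the real part of its logarithmic derivative at $1+\eta$ is the sum of $\Re(1+\eta-\rho')^{-1}$ over its zeros $\rho'$, minus the same sum over its at most eight poles. So it is at least $S(\eta,t)-8/\eta$.

On the other hand, the finite places contribute a non-positive amount to this logarithmic derivative, by \cite[Lemma a]{HR}. The conductor and the gamma factors contribute at most $O(\log(\sfC+|t|))$, by Stirling's formula.
\end{proof}

\begin{lemma}\label{lem:gln}
Let $\varepsilon_{ij}$ be $1$ if $k_i=k_j$, and $0$ otherwise. For $t\in\R$ we have
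\begin{equation}\label{eq:log-derivative}
-m(it)^{-1}m'(it)=2\varepsilon_{ij}S(0,t)+O(\log(\sfC+|t|)),
\end{equation}
and
\begin{equation}\label{eq:d-gln}
\fd_\alpha(it)\ll\varepsilon_{ij}S(0,t)+\log(\sfC+|t|).
\end{equation}
\end{lemma}

\begin{proof}
We normalize by $L$- and $\epsilon$-factors as in \cite[(2.1)]{MS}. By \cite[\S4]{MS} there is $c>0$, depending only on $G$, such that every local operator $R_v$, including $R_\infty$, is holomorphic in $\Re s>-c$.

As in \cite{FLM15}, we apply the inequality of Borwein and Erd\'elyi \cite{BE} to the matrix coefficients. It implies that a rational function $f$ with $|f|\le1$ on the unit circle, and with poles $z_j$, satisfies
\[ |f'(z)|\le\sum_j\frac{\big||z_j|^2-1\big|}{|z-z_j|^2}\qquad(|z|=1), \]
where a pole at $\infty$ contributes $1$. Likewise, if $|f|\le1$ on $i\R$ and $f$ has poles $s_j$, then $|f'(it)|\le2\sum_j|\Re s_j|^{-1}$. At a finite place the non-zero poles have $|z_j|\ge2^c$. So (R1) and (R2) give
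\[ \|R_v'(it)\|\ll(1+v(\mathfrak q))\log q_v,\qquad\|R_\infty'(it)\|\ll\log\sfC. \]
Hence $\|R'(it)\|\ll\log\sfC$.

The $L$-function of a pair of Speh representations is a product of shifts of $L(s,\sigma_i\times\tilde\sigma_j)$, and the quotient that defines $n$ telescopes. Up to a constant factor,
\[ n(s)=\fn^{k_ik_js}\prod_a\frac{L^*(s-a)}{L^*(1+s+a)},\qquad a=\frac{|k_i-k_j|}2,\ \frac{|k_i-k_j|}2+1,\ \dots,\ \frac{k_i+k_j}2-1. \]
By the functional equation and Hadamard factorization,
\[ -\frac{n'}{n}(it)=-k_ik_j\log\fn+2\sum_a\Re\frac{(L^*)'}{L^*}(1+a+it)=2\sum_aS(a,t)+O(\log\sfC). \]
For $a=0$ a pole at $1$ contributes nothing here, because $\Re(1/it)=0$. Lemma \ref{lem:zeros} bounds the terms with $a\ge\frac12$, and $a=0$ occurs exactly when $k_i=k_j$. This proves \eqref{eq:log-derivative}.

The formula for $n$ also shows that $Z_\alpha$ consists of $O(1)$ positive half-integers. This gives \eqref{eq:d-gln}.
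\end{proof}

\subsection{Proof of Theorem \ref{thm:gln}}

Let $0<\eta\ll1$. The indicator function of $[-\eta,\eta]$ is at most $2\eta^2/(\eta^2+t^2)$. By the semigroup property of the Poisson kernel and Lemma \ref{lem:zeros},
\[ \int_{t_0-\eta}^{t_0+\eta}S(0,t)\dd t\le2\pi\eta\,S(\eta,t_0)\ll1+\eta\log(\sfC+|t_0|). \]
Suppose that $\eta\asymp h$ and $|t_0|\ll\|\lambda_0\|$. Since $h\ell(\lambda_0)\ge1$, the bound \eqref{eq:d-gln} gives
\[ \int_{t_0-\eta}^{t_0+\eta}\big(\|T\|+\delta^{-2}+\fd_\alpha(it)\big)\dd t\ll h\ell(\lambda_0). \]
We integrate Theorem \ref{thm:pointwise} as in the proof of Theorem \ref{thm:general}, now over boxes with sides $O(h)$. The result is $O((h\ell(\lambda_0))^r)$. \qed

\subsection{Proofs of Theorem \ref{thm:zeros} and Corollary \ref{cor:pointwise}}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Let $k_i=k_j$, and put $it:=\lambda_i-\lambda_j$ and $\eta:=z(\lambda)$. Every zero $\rho$ satisfies $|1+\eta+it-\rho|\le2|1+it-\rho|$. Hence
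\[ S(0,t)\le4S(\eta,t)\ll z(\lambda)^{-1}+\ell(\lambda). \]
If $w\pi\cong\pi$, then $z(w\lambda)=z(\lambda)$. So (1) follows from \eqref{eq:d-gln} and Theorem \ref{thm:pointwise}.

In the situation of (2), Langlands' formula is exact and only $w=1$ contributes to \eqref{eq:omega}. By \eqref{eq:log-derivative} there is a constant $c>0$ such that
\begin{equation}\label{eq:rank-one-gln}
\|\Lambda^T\Eis(\varphi,\lambda)\|_2^2=\la\calM^T(\lambda,\lambda)\varphi,\varphi\ra=cS(0,t)+O(\ell(\lambda)).
\end{equation}
For $t=\Im\rho$ we have $S(0,t)\ge(1-\Re\rho)^{-1}$, which proves (2).
\end{proof}

\begin{remark}\label{rem:window}
Keep the setting of Theorem \ref{thm:zeros}(2), and let $\lambda_0$ correspond to $\Im\rho$. Suppose that the bound of Theorem \ref{thm:gln} held for some radius $h$. Then \eqref{eq:rank-one-gln} would give
\[ \arctan\frac h{1-\Re\rho}\ll h\ell(\lambda_0). \]
If $h\ell(\lambda_0)$ is small enough in terms of the implied constant, this forces $1-\Re\rho\gg\ell(\lambda_0)^{-1}$. So an extension of Theorem \ref{thm:gln} to radii $h=o(\ell(\lambda_0)^{-1})$ would already give standard zero-free regions for all pairs $\sigma_1\not\cong\sigma_2$.
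\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:pointwise}]
We apply Theorem \ref{thm:zeros}(1). In case (1) we have $z(\lambda)=1$.

In case (2) only $L$-functions of type $\GL_1\times\GL_a$ with $a\le3$, or $\GL_2\times\GL_2$, occur. By work of Hoffstein--Ramakrishnan, Banks and Ramakrishnan--Wang, collected in \cite[Proposition 1.1]{TZ}, these have standard zero-free regions, apart from possible exceptional zeros of factors that are quadratic Hecke $L$-functions. For a given level only finitely many quadratic characters can occur. Thus $z(\lambda)\gg\ell(\lambda)^{-1}$, with the stated dependence.

In case (3) the theorem of Harcos and Thorner \cite{HT} gives $z(\lambda)\gg_{\pi,\epsilon}(1+\|\lambda\|)^{-\epsilon}$.
\end{proof}

\end{document}
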